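\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Mixing for BO on the line]
{Invariant measures and mixing for the Benjamin-Ono equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the circle, all solutions of the Benjamin-Ono equation are almost periodic in time and the Gibbs measures are not ergodic.
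We show that the opposite holds in infinite volume.
For conservation laws at the level $H^{k/2}$, with any $k\geq 2$, we construct Gibbs states on the line and a global flow which preserves them.
We prove that this flow is mixing in almost every pure phase. In particular, time averages coincide with space averages.
The main ingredient is that a perturbation of the datum which is statistically invisible can translate the solution at a late time by any prescribed amount, in space and in time.
In an appendix we compare the long time behaviour on the circle and on the line.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
The works of Tzvetkov, Visciglia and Deng \cite{tz,TV,TV1,TV2,D,DTV} attach an invariant weighted gaussian measure to each conservation law of the Benjamin-Ono equation on the circle, starting from the energy.
Their purpose is to understand the long time behaviour, and by Poincar\'e's theorem they give recurrence.
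Statistical mechanics asks for more, namely ergodicity and decay of time correlations (see \cite{LRS}).
On the circle this is false. Answering the two questions in the appendix of \cite{TV2}, G\'erard and Kappeler \cite{GK} constructed global Birkhoff coordinates and proved that every $L^2$ solution is almost periodic (see also \cite{GKT}).

It is therefore natural to look for ergodic behaviour in infinite volume.
Invariant measures on the line are known for NLS \cite{B,BS}, KdV \cite{KMV} and mKdV \cite{FKV}.
Ergodic properties of infinite Hamiltonian systems are known for hard rods \cite{Si,AGL} and for harmonic crystals \cite{LL}, and McKean \cite{Mc} proved ergodicity for the sinh-Gordon equation on the line.
We are not aware of a proof of mixing for KdV, NLS or Benjamin-Ono at thermal equilibrium. In this paper we give one for the Benjamin-Ono equation
\begin{equation}\label{bo}
\partial_t u=\partial_x(|D|u-u^2),\qquad D=-i\partial_x,\quad u(t,x)\in\R .
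\end{equation}
The substitution $u(t,x)\mapsto -2u(t,-x)$ gives the normalization of \cite{TV2}.

We first describe the measures in finite volume. Let $\ell\geq 1$ and let $u$ be a function with zero mean on $\T_\ell=\R/2\pi\ell\Z$.
Denote by $\Pi$ the projector on the nonnegative frequencies. The Lax operator $L_uf=Df-\Pi(uf)$, acting on the range of $\Pi$, has eigenvalues $\lambda_0<\lambda_1<\cdots$, which are conserved by \eqref{bo}. Hence any function $G$ of polynomial growth gives a conservation law
\begin{equation}\label{defH}
H(u)=\ell\sum_{n\geq 0}\Big(\int_{n/\ell}^{(n+1)/\ell}G(\lambda)\,d\lambda-\int_{\lambda_n}^{\lambda_n+1/\ell}G(\lambda)\,d\lambda\Big).
\end{equation}
For $G=\lambda^{k+1}$ the quadratic part of $4\pi H$ is $\|u\|_{\dot H^{k/2}}^2$. For $k=0,1,2$, expanding the product formula of \cite[Proposition~3.1]{GK} shows that $4\pi H$ equals
$$
\int u^2,\qquad \int \Big(u|D|u-\frac23u^3\Big),\qquad \int\Big(u_x^2-\frac32u^2|D|u+\frac12u^4\Big).
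$$
Up to normalization, these are the energies $E_0$, $E_{1/2}$, $E_1$ of \cite{TV2}.
From now on we fix $k\geq 2$ and $G\in C^\infty(\R)$ such that, with $\la\lambda\ra=(1+\lambda^2)^{1/2}$ and $c>0$,
\begin{equation}\label{hypG}
G'(\lambda)\geq c\la\lambda\ra^k,\qquad |G^{(j+1)}(\lambda)|\leq C_j\la\lambda\ra^{k-j},\quad j\geq 0 .
\end{equation}
For even $k$ one can take $G=\beta(\lambda^{k+1}+\lambda)$, at any inverse temperature $\beta>0$.
For odd $k$ one has to modify $\lambda^{k+1}$ on $\lambda\leq 1$, which plays the role of the cut-offs in \cite{TV}.

To give a meaning to $e^{-H}du$ we use the finite gap manifolds instead of Fourier truncations.
Let $(\zeta_n)_{n\geq1}$ be the Birkhoff coordinates of $u$ (see Section~\ref{structure}) and let $\U_N=\{\zeta_n=0,\ n>N\}$.
This is an invariant symplectic manifold of smooth functions, and its Liouville measure is the Lebesgue measure on $\C^N$. We set
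\begin{equation}\label{rho}
d\rho_{\ell,N}=Z_{\ell,N}^{-1}\,e^{-H}\,d\zeta_1\cdots d\zeta_N\quad\hbox{on }\U_N .
\end{equation}
Invariant measures defined in Birkhoff coordinates were first considered in \cite{tz2}.
Fix $a\in(\frac{49}{100},\frac12)$ and let $\X$ be the separable Banach space of real $u\in L^2_{loc}(\R)$ such that $\la j\ra^{-a}\|u\|_{L^2(j,j+1)}\to0$ as $|j|\to\infty$, with the norm
$$
\|u\|_\X=\sup_{j\in\Z}\la j\ra^{-a}\|u\|_{L^2(j,j+1)} .
$$
We regard $\rho_{\ell,N}$ as a probability measure on $\X$. A \emph{Gibbs state} is a weak limit of a sequence $\rho_{\ell_j,N_j}$ with $\ell_j\to\infty$ and $N_j\geq\ell_j^2$.
We write $\tau_bu=u(\cdot+b)$, we denote by $\mu^\psi$ the image of a measure $\mu$ under $u\mapsto u+\psi$, and $\|\cdot\|_{TV}$ is the total variation norm.

\begin{thm}\label{states}
The measures $\rho_{\ell,N}$ form a tight family on $\X$, so Gibbs states exist. Every Gibbs state $\mu$ is invariant under translations and satisfies
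\begin{equation}\label{TV}
\|\mu^\psi-\mu\|_{TV}\leq C\|\psi\|_{H^k(\R)},\qquad \forall\,\psi\in C_c^\infty(\R;\R).
\end{equation}
\end{thm}

\begin{thm}\label{flow}
There are Borel sets $\X_t\subset\X$ and Borel maps $\Phi_t:\X_t\to\X$, $t\in\R$, which do not depend on $G$, commute with translations, and satisfy $\Phi_s\circ\Phi_t=\Phi_{s+t}$ wherever the left hand side is defined. They have the following properties.
\begin{itemize}
\item[(i)] Let $u_j$ be smooth periodic solutions of \eqref{bo}, with arbitrary periods. If $u_j(0)\to u$ and $u_j(t)\to v$ in $\X$, then $u\in\X_t$ and $v=\Phi_t(u)$.
\item[(ii)] Let $\mu=\lim\rho_{\ell_j,N_j}$ be a Gibbs state. For every $t$, $\mu(\X_t)=1$ and $\Phi_t$ preserves $\mu$. The law of $(u(0),u(t))$ under $\rho_{\ell_j,N_j}$ converges to the law of $(u,\Phi_t(u))$ under $\mu$.
\item[(iii)] For $\mu$ almost every $u$, the function $t\mapsto\Phi_t(u)$ belongs to $L^2_{loc}(\R;\X)$ and solves \eqref{bo} in the sense of distributions, with initial datum $u$.
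\end{itemize}
\end{thm}

Let $\I$ be the $\sigma$-algebra of translation invariant Borel sets, and let $\mu=\int\mu_\iota\,dP(\iota)$ be the decomposition of $\mu$ into measures which are ergodic under translations. We call the $\mu_\iota$ the \emph{pure phases} of $\mu$. Our main result is the following.

\begin{thm}\label{main}
Let $\mu$ be a Gibbs state.
\begin{itemize}
\item[(i)] For all $A,B\in L^2(\mu)$,
$$
\lim_{|t|\to\infty}\int A\cdot(B\circ\Phi_t)\,d\mu=\int\E(A|\I)\,\E(B|\I)\,d\mu .
$$
\item[(ii)] Almost every pure phase $\mu_\iota$ has no atoms, is invariant under every $\Phi_t$, and is mixing: for all $A,B\in L^2(\mu_\iota)$,
$$
\lim_{|t|\to\infty}\int A\cdot(B\circ\Phi_t)\,d\mu_\iota=\int A\,d\mu_\iota\int B\,d\mu_\iota .
$$
\end{itemize}
\end{thm}

Let us explain the mechanism. By Galilean invariance, adding the constant $b/2t$ to the datum translates the solution at time $t$ by $b$.
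Near the origin, that solution depends essentially on the datum in a region of size $|t|$. It is thus enough to add the constant in a slightly larger region, and by \eqref{TV} this hardly changes the measure.
An observer at time $0$ is therefore unable to tell whether the solution at time $t$ has been translated, and decorrelation in time follows from the ergodic theorem in space.
In the same way, a perturbation which is linear in $x$ produces a translation in time. This shows that the flow cannot move one pure phase to another.

There are two difficulties. The first one is to justify the above picture up to time $t$, with constants which do not grow with $t$.
We use the operator $X^*-2tL_u$ of G\'erard's explicit formula \cite{G}. The formula itself involves $\Pi u$, which is not in $L^2(\R)$ here, so we express the solution through an eigenvector of this operator.
The second difficulty is to obtain \eqref{TV} uniformly in the volume. The manifolds $\U_N$ are invariant under the flow but not under $u\mapsto u+\psi$, and this creates an error term at the truncation frequency. It replaces the error term estimated in \cite{TV2}, and we shall see that it has a sign.
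The use of a slowly varying symmetry of small cost goes back to the Mermin-Wagner argument \cite{MW,Pf}. The passage to infinite volume through the invariance of periodic measures follows the general strategy of \cite{B}.

We do not prove that the Gibbs state is unique, or that it consists of a single pure phase. By Theorem~\ref{main}, coexistence of phases is the only possible obstruction to the mixing of $\mu$ itself.
We also do not compare \eqref{rho} with the construction by Fourier truncation, and the levels $k=0,1$ are not covered.

%%%%%%%%%%%%%%%%%%%%
\section{On the structure of the finite gap manifolds}\label{structure}
In this section and in the next two we work on $\T_\ell$, and constants do not depend on $\ell$ or $N$ unless otherwise stated. We use the notation
$$
\la f,g\ra=\frac1{2\pi\ell}\int_{\T_\ell}f\bar g\,dx,\qquad e_m=e^{imx/\ell},\qquad u_m=\la u,e_m\ra ,
$$
and $S$ is the multiplication by $e_1$ on the range of $\Pi$. For functions $A,B$ of $u$, smooth on some $H^s$, we set
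\begin{equation}\label{br1}
[A,B]=\sum_{m\geq1}\frac m{\ell^2}\Big(\frac{\partial A}{\partial u_m}\overline{\frac{\partial B}{\partial u_m}}-\frac{\partial A}{\partial \bar u_m}\overline{\frac{\partial B}{\partial \bar u_m}}\Big).
\end{equation}
This is a constant multiple of the Poisson bracket of $A$ and $\bar B$. We only use it when $A$ or $B$ depends on finitely many Fourier coefficients.

Let $\zeta_n=\sqrt{\gamma_n}\,e^{i\theta_n}$, $n\geq1$, be the Birkhoff coordinates of the $2\pi$-periodic function $\ell u(\ell x)$. We put $\zeta_0=1$, $\theta_0=0$, $\partial_n=\partial/\partial\zeta_n$ and $\bar\partial_n=\partial/\partial\bar\zeta_n$.
We shall use the following known results.

\begin{thm}[\cite{GK,GKT,GKT2}]\label{birk}
For $s\geq0$, the map $u\mapsto(\zeta_n)_{n\geq1}$ is a real analytic diffeomorphism from the real $H^s$ functions with zero mean onto the sequences with $\sum n^{2s+1}|\zeta_n|^2<\infty$.
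\begin{itemize}
\item[(i)] It is canonical, that is
\begin{equation}\label{br2}
[A,B]=\sum_{n\geq1}\big(\partial_nA\,\overline{\partial_nB}-\bar\partial_nA\,\overline{\bar\partial_nB}\big).
\end{equation}
\item[(ii)] One has $\lambda_n=\ell^{-1}(n-\sum_{j>n}\gamma_j)$ and $\la u,u\ra=2\ell^{-2}\sum n\gamma_n$. The flow of \eqref{bo} and the translations preserve the actions $\gamma_n$, and shift the angles $\theta_n$ by amounts which do not depend on the angles.
\item[(iii)] For $u\in\U_N$ there is an orthonormal basis with $L_uf_n=\lambda_nf_n$, such that $Sf_n=f_{n+1}$ for $n\geq N$ and
$$
\la1,f_n\ra=a_n\zeta_n,\qquad
\la S^*f_j,f_n\ra=\begin{cases}a_{nj}&\hbox{if }j=n+1,\\ a_{nj}\,\zeta_{n+1}\bar\zeta_j&\hbox{if }j\neq n+1.\end{cases}
$$
The coefficients $a_n$, $a_{nj}$ are real. Up to sign, they are finite products of powers of affine functions of $\gamma_1,\dots,\gamma_N$ which are bounded away from zero.
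\end{itemize}
\end{thm}

The formulas in (iii) are those on which the inverse spectral formula of \cite{GK} is based. They have the following consequence.

\begin{lem}\label{postype}
Let $m\geq1$. On $\U_N$, the function $u_m$ is a finite sum of terms
$$
c_\alpha(\gamma)\exp\Big(i\sum_{0\leq j<N}\alpha_j(\theta_{j+1}-\theta_j)\Big),\qquad \alpha_j\in\{0,1,2,\dots\},\quad \sum_j\alpha_j=m .
$$
These terms are smooth in $(\zeta_1,\dots,\zeta_N)$, and all their derivatives grow at most polynomially, with constants depending on $\ell$, $N$, $m$.
\end{lem}
\begin{proof}
Since $\Pi u=-L_u1$, we have
$$
u_m=-\la S^{*m}L_u1,1\ra=-\sum_{j_0,\dots,j_m}\lambda_{j_0}\la1,f_{j_0}\ra\Big(\prod_{i=1}^m\la S^*f_{j_{i-1}},f_{j_i}\ra\Big)\overline{\la1,f_{j_m}\ra}.
$$
By Theorem~\ref{birk}(iii), only $j_0\leq N$ and $j_1,\dots,j_m<N$ contribute, and the phase of the general term is
$$
\theta_{j_0}+\sum_{i=1}^m(\theta_{j_i+1}-\theta_{j_{i-1}})-\theta_{j_m}=\sum_{i=1}^m(\theta_{j_i+1}-\theta_{j_i}).
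$$
The last assertion follows from the form of $a_n$ and $a_{nj}$.
\end{proof}

We call \emph{holomorphic polynomial} a polynomial $B$ in $u_1,u_2,\dots$, not involving their conjugates. By Lemma~\ref{postype}, on every $\U_N$ its Fourier expansion in the angles is a finite sum $B=\sum_\alpha B_\alpha$ in which all $\alpha_j$ are nonnegative.

Set $p(\lambda)=\ell(G(\lambda+1/\ell)-G(\lambda))$. Then
\begin{equation}\label{Hp}
H=\sum_{n\geq0}\int_{\lambda_n}^{n/\ell}p(\lambda)\,d\lambda,\qquad
c\la\lambda\ra^k\leq p\leq C\la\lambda\ra^k,\qquad|p''|\leq C\la\lambda\ra^{k-2}.
\end{equation}
By Theorem~\ref{birk}, for large $s$ this series converges locally uniformly on $H^s$ together with its derivatives. We introduce
$$
\omega_n=\frac{\partial H}{\partial\gamma_n}=\frac1\ell\sum_{j<n}p(\lambda_j),\qquad
\Omega B=[B,H]=-i\sum_{n\geq1}\omega_n\frac{\partial B}{\partial\theta_n}.
$$
For a holomorphic polynomial we obtain
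\begin{equation}\label{Oalpha}
\Omega B=\sum_\alpha\Omega_\alpha B_\alpha,\qquad\Omega_\alpha=\frac1\ell\sum_j\alpha_j\,p(\lambda_j)\geq\frac c\ell\sum_j\alpha_j .
\end{equation}
Since the $\lambda_j$ are at distance at least $1/\ell$ from each other, we also have
\begin{equation}\label{omlow}
\omega_n\geq c\,\frac n\ell\,\Big\la\frac n\ell\Big\ra^k .
\end{equation}
In particular \eqref{rho} defines a probability measure with finite moments of all orders. It is invariant under all rotations of the angles, hence under translations and under the flow of \eqref{bo}.

%%%%%%%%%%%%%%%%%%%%
\section{Some useful positivity relations}
Until the end of Section~\ref{unif}, $\E$ is the expectation with respect to $\rho_{\ell,N}$. On $\U_N$ we define
$$
{\mathcal R}(A,B)=\sum_{n>N}\partial_nA\,\overline{\partial_nB}.
$$
This is the contribution to the bracket of the directions which are transverse to $\U_N$.

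\begin{prop}\label{kms}
Let $B$ be a holomorphic polynomial. Let $A$ be smooth on some $H^s$, with $A$ and its first derivatives of polynomial growth on every finite gap manifold. Then, on $\U_N$, $\bar\partial_nB=0$ for $n>N$, and
\begin{equation}\label{kms1}
\E[A,B]=\E\big(A\,\overline{\Omega B}\big)+\E\,{\mathcal R}(A,B).
\end{equation}
Moreover
\begin{equation}\label{kms2}
\E\,{\mathcal R}(\Omega B,B)\geq\ell^{-1}p(N/\ell)\,\E\,{\mathcal R}(B,B)\geq0 .
\end{equation}
\end{prop}
\begin{proof}
Fix $n>N$ and expand $B=\sum B_\alpha$ on $\U_n$. The exponent of $e^{i\theta_l}$ in $B_\alpha$ is $\alpha_{l-1}-\alpha_l$, with $\alpha_n=0$.
The rotations of $\zeta_{N+1},\dots,\zeta_n$ fix the points of $\U_N$. Hence, at such a point, $\bar\partial_nB_\alpha\neq0$ requires $\alpha_{n-1}=-1$, which is impossible. In the same way, $\partial_nB_\alpha\neq0$ requires
\begin{equation}\label{ones}
\alpha_N=\dots=\alpha_{n-1}=1 .
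\end{equation}
As $\sum\alpha_j$ is bounded in terms of $B$, only finitely many $n$ contribute to ${\mathcal R}(A,B)$, and the terms $n>N$ in \eqref{br2} add up to ${\mathcal R}(A,B)$.
For $n\leq N$ we write
$$
\partial_nA\,\overline{\partial_nB}-\bar\partial_nA\,\overline{\bar\partial_nB}=\partial_n(A\,\bar\partial_n\bar B)-\bar\partial_n(A\,\partial_n\bar B)
$$
and integrate by parts against $e^{-H}$. Since $\partial_nH=\omega_n\bar\zeta_n$, we get \eqref{kms1}.

The function $\Omega_\alpha$ depends only on the actions, so $\partial_n\Omega_\alpha=0$ on $\U_N$ for $n>N$. The nonzero functions $\partial_nB_\alpha$, for fixed $n$, carry distinct characters of $(\theta_1,\dots,\theta_N)$. Therefore
$$
\E\big(\partial_n(\Omega B)\,\overline{\partial_nB}\big)=\sum_\alpha\E\big(\Omega_\alpha|\partial_nB_\alpha|^2\big).
$$
By \eqref{ones} and $\lambda_N=N/\ell$, we have $\Omega_\alpha\geq\ell^{-1}p(N/\ell)$ in each nonzero term. This gives \eqref{kms2} and completes the proof of Proposition~\ref{kms}.
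\end{proof}

For $m\geq1$ we set
$$
b_m=\frac{\partial H}{\partial\bar u_m},\qquad h_m=\frac{\partial^2H}{\partial u_m\partial\bar u_m}.
$$

\begin{cor}\label{fisher}
We have
$$
\E|b_m|^2\leq\E h_m,\qquad\E\,{\mathcal R}(u_m,u_m)\leq\frac{m^2}{\ell^3p(N/\ell)}\,\E h_m .
$$
\end{cor}
\begin{proof}
By \eqref{br1}, $\Omega u_m=m\ell^{-2}b_m$ and $[\Omega u_m,u_m]=m^2\ell^{-4}h_m$. Thus \eqref{kms1}, with $A=\Omega u_m$ and $B=u_m$, reads
$$
m^2\ell^{-4}\,\E h_m=m^2\ell^{-4}\,\E|b_m|^2+\E\,{\mathcal R}(\Omega u_m,u_m).
$$
Both bounds follow from \eqref{kms2}.
\end{proof}

Fix a real $\varphi\in C_c^\infty(\frac12,2)$ with $\sum_{\Lambda\in2^\Z}\varphi(\xi/\Lambda)=1$ for $\xi>0$, and let $\Delta_\Lambda=\varphi(D/\Lambda)$.

\begin{cor}\label{sixth}
For every $\Lambda\in2^\Z$ we have $\E|\Delta_\Lambda u(0)|^6\leq C\Lambda^3$.
\end{cor}
\begin{proof}
The function $B=\Delta_\Lambda u(0)$ is a linear holomorphic polynomial, and $[B,B]\leq C\Lambda^2$ by \eqref{br1}. For $q\geq1$, all the terms $(B^q)_\alpha$ have $\sum\alpha_j\geq\ell\Lambda/2$. By \eqref{Oalpha} and \eqref{kms1},
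$$
c\Lambda\,\E|B|^{2q}\leq\E\big(B^q\,\overline{\Omega B^q}\big)\leq\E[B^q,B^q]\leq Cq^2\Lambda^2\,\E|B|^{2q-2}.
$$
We apply this with $q=1,2,3$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Estimates uniform in the volume}\label{unif}
For $\sigma\geq0$ we set
$$
Y_\sigma=\frac1\ell\sum_{n\geq0}\int_{\lambda_n}^{n/\ell}\la\lambda\ra^\sigma d\lambda .
$$
Notice that $\la u,u\ra=2Y_0$.

\begin{lem}\label{actions}
If $0\leq\sigma<k-1$, then $\E Y_\sigma\leq C_\sigma$.
\end{lem}
\begin{proof}
An integration by parts in $\gamma_n$ gives $\E(\gamma_n^q\omega_n)=q\,\E\gamma_n^{q-1}$ for $n\leq N$ and $q\geq1$. By \eqref{omlow} and induction,
$\|\gamma_n\|_{L^q}\leq C_q(n/\ell)^{-1}\la n/\ell\ra^{-k}$.
Let $\delta_n=n/\ell-\lambda_n=\ell^{-1}\sum_{j>n}\gamma_j$. The Minkowski inequality yields
$$
\|\delta_n\|_{L^q}\leq C_q\,\vartheta\Big(\frac{n+1}\ell\Big),\qquad\vartheta(y)=\log(1+y^{-k}).
$$
Since $Y_\sigma\leq C\ell^{-1}\sum_n\delta_n(\la n/\ell\ra^\sigma+\delta_n^\sigma)$, we obtain
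$$
\E Y_\sigma\leq C\int_0^\infty\vartheta(y)\big(\la y\ra^\sigma+\vartheta(y)^\sigma\big)dy,
$$
which is finite for $\sigma<k-1$.
\end{proof}

The next estimates are deterministic.

\begin{lem}\label{hessian}
Let $u\in\U_N$, $m\geq1$ and $\sigma\geq0$. Then
\begin{equation}\label{hess}
|h_m|\leq C\ell\,\la m/\ell\ra^{2k}(1+Y_{k-2})
\end{equation}
and
\begin{equation}\label{specmom}
\big\la(1+L_u^2)^{1+\sigma/2}1,1\big\ra\leq C_\sigma(1+Y_\sigma).
\end{equation}
\end{lem}
\begin{proof}
Let $\xi=m/\ell$ and $Z_{jn}=\la S^mf_n,f_j\ra$. For $n\geq N$ we have $S^mf_n=f_{n+m}$. Hence, for $n<N$, $Z_{jn}$ vanishes unless $j<N+m$.
In the sums below, $n<N$ and $j<N+m$. Put
$$
d_{jn}=\lambda_j-\lambda_n-\xi,\qquad r_j=1-\sum_n|Z_{jn}|^2=1-\|S^{*m}f_j\|^2\geq0 .
$$
Since $S^{*m}S^m=1$ and $S^{*m}L_uS^m=L_u+\xi$, for every $n$ we have
\begin{equation}\label{sumrule}
\sum_j|Z_{jn}|^2=1,\qquad\sum_jd_{jn}|Z_{jn}|^2=0 .
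\end{equation}
We denote by $p^{[1]}$ and $p^{[2]}$ the first and second divided differences of $p$.

Adding $ze_m+\bar ze_{-m}$ to $u$ replaces $L_u$ by $L_u-zS^m-\bar zS^{*m}$. Second order perturbation theory for the simple eigenvalues in \eqref{Hp} gives
$$
h_m=-\sum_{j,n}p^{[1]}(\lambda_n,\lambda_j)|Z_{jn}|^2+\frac1\xi\sum_{N\leq j<N+m}p(\lambda_j).
$$
The last sum comes from the couplings between $f_l$ and $f_{l+m}$, $l\geq N$. They cancel in the variation of each eigenvalue of index at least $N+m$. Next we use
\begin{multline*}
\xi\,p^{[1]}(\lambda_n,\lambda_j)=p(\lambda_j)-p(\lambda_n)-d_{jn}\,p^{[1]}(\lambda_n,\lambda_n+\xi)\\
-d_{jn}^2\,p^{[2]}(\lambda_n,\lambda_n+\xi,\lambda_j)
\end{multline*}
together with \eqref{sumrule}, and we obtain
\begin{equation}\label{hform}
\xi h_m=\sum_jp(\lambda_j)r_j+\sum_{j,n}p^{[2]}(\lambda_n,\lambda_n+\xi,\lambda_j)\,d_{jn}^2|Z_{jn}|^2 .
\end{equation}

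Let now $g(\lambda)=\la\lambda\ra^{2+\sigma}$, so that $g''\sim\la\lambda\ra^\sigma$. Expanding $g(\lambda_j)$ around $\lambda_n+\xi$ and using \eqref{sumrule} again, we get
\begin{align}\label{Jm}
J&:=\sum_jg(\lambda_j)r_j+\sum_{j,n}g^{[2]}(\lambda_n+\xi,\lambda_n+\xi,\lambda_j)\,d_{jn}^2|Z_{jn}|^2\\
\nonumber&=\sum_jg(\lambda_j)-\sum_ng(\lambda_n+\xi)\\
\nonumber&=\sum_{0\leq l<m}g(l/\ell)+\sum_n\int_{\lambda_n}^{n/\ell}\int_0^\xi g''(\lambda+\eta)\,d\eta\,d\lambda
\leq Cm\la\xi\ra^{2+\sigma}(1+Y_\sigma).
\end{align}
All the terms in the first line are nonnegative. For $m=1$ we have $r_j=|\la1,f_j\ra|^2$, and \eqref{specmom} follows.

Finally take $\sigma=k-2$. Then $p\leq Cg$, and $g^{[2]}(x,x,y)\geq c(\la x\ra+\la y\ra)^{k-2}$. By \eqref{Hp},
$$
|p^{[2]}(\lambda_n,\lambda_n+\xi,\lambda_j)|\leq C\la\xi\ra^{k-2}g^{[2]}(\lambda_n+\xi,\lambda_n+\xi,\lambda_j).
$$
Thus \eqref{hform} gives $\xi|h_m|\leq C\la\xi\ra^{k-2}J$, and \eqref{hess} follows from \eqref{Jm}. This completes the proof of Lemma~\ref{hessian}.
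\end{proof}

\begin{lem}\label{moments}
Let $r=100/49$. For every interval $I$ of length one,
$$
\E\|u\|_{L^r(I)}^r+\E\|u\|_{H^{1/100}(I)}^2\leq C .
$$
\end{lem}
\begin{proof}
Let $\|\cdot\|_q$ be the $L^q$ norm for the product of $\rho_{\ell,N}$ and the normalized Lebesgue measure on $\T_\ell$. By Lemma~\ref{actions}, $\|u\|_2\leq C$. By Corollary~\ref{sixth} and translation invariance, $\|\Delta_\Lambda u\|_6\leq C\Lambda^{1/2}$.

Let $\Lambda,M\geq1$ and $w={\bf 1}_{[-M,M]}(L_u)\Pi u$. Since $\Pi u=-L_u1$, the bound \eqref{specmom} and Lemma~\ref{actions}, both with $\sigma=1/2$, give
$\|\Pi u-w\|_2\leq CM^{-1/4}$.
Moreover $Dw=L_uw+\Pi(uw)$, and $\Delta_\Lambda D^{-1}$ is the convolution with a kernel of $L^1$ norm $O(1/\Lambda)$. Therefore
$$
\|\Delta_\Lambda w\|_1\leq C\Lambda^{-1}\big(\|L_uw\|_2+\|u\|_2\|w\|_2\big)\leq CM/\Lambda,
$$
and by interpolation with $L^2$ we get $\|\Delta_\Lambda w\|_{6/5}\leq C(M/\Lambda)^{2/3}$. It follows that
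\begin{align*}
\|\Delta_\Lambda u\|_2^2&\leq\|\Delta_\Lambda u\|_6\|\Delta_\Lambda w\|_{6/5}+C\|u\|_2\|\Pi u-w\|_2\\
&\leq C\Lambda^{-1/6}M^{2/3}+CM^{-1/4}.
\end{align*}
The choice $M=\Lambda^{1/8}$ gives $\|\Delta_\Lambda u\|_2\leq C\Lambda^{-1/64}$, which implies the $H^{1/100}$ bound.
Interpolating with $L^6$, we find
$\|\Delta_\Lambda u\|_r\leq C\Lambda^{-\varepsilon}$ for $\Lambda\geq1$, where $\varepsilon=\frac{97}{6400}-\frac3{200}>0$.
For $\Lambda<1$ we use $\|\Delta_\Lambda u\|_r\leq C\Lambda^{1/2}$. Summing over $\Lambda$ gives $\|u\|_r\leq C$, and we conclude by translation invariance.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{states}}
Since $ar>1$, Lemma~\ref{moments} gives
\begin{equation}\label{tail}
\E\sup_{|j|\geq J}\la j\ra^{-ar}\|u\|^r_{L^2(j,j+1)}\leq C\la J\ra^{1-ar},\qquad J\geq0 .
\end{equation}
Together with the local $H^{1/100}$ bound and the Rellich theorem, this shows that the measures $\rho_{\ell,N}$ are tight on $\X$. Their limits are invariant under translations.

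Let $\mu$ be a Gibbs state. Let $\psi,\psi_1,\dots,\psi_d$ be real Schwartz functions with compactly supported Fourier transforms, and let
\begin{equation}\label{cyl}
A(u)=F\Big(\int_\R u\psi_1,\dots,\int_\R u\psi_d\Big),
\end{equation}
where $F$ is real, smooth, and bounded with all its derivatives. We denote by $\partial_\psi$ the derivative in the direction $\psi$. With $\xi_m=m/\ell$ and $\hat\psi(\xi)=\int e^{-ix\xi}\psi\,dx$, we set
$$
\psi^\ell=\frac1{2\pi\ell}\sum_{m\neq0}\hat\psi(\xi_m)e_m,\qquad
B=\frac1{2\pi}\sum_{m\geq1}\frac{\overline{\hat\psi(\xi_m)}}{\xi_m}\,u_m .
$$
By \eqref{br1}, $\partial_{\psi^\ell}A=2\,{\rm Re}\,[A,B]$ and $\partial_{\psi^\ell}H=2\,{\rm Re}\,\Omega B$. Hence \eqref{kms1} gives the Gibbs relation
\begin{equation}\label{gibbs}
\E\,\partial_{\psi^\ell}A=\E\big(A\,\partial_{\psi^\ell}H\big)+2\,{\rm Re}\,\E\,{\mathcal R}(A,B).
\end{equation}

By Lemmas~\ref{actions} and \ref{hessian}, $\E h_m\leq C\ell\la\xi_m\ra^{2k}$. For $N\geq\ell^2$ we have $p(N/\ell)\geq c\ell^2$, so Corollary~\ref{fisher} yields
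$$
\E|b_m|^2\leq C\ell\la\xi_m\ra^{2k},\qquad\E\,{\mathcal R}(u_m,u_m)\leq C\ell^{-2}\xi_m^2\la\xi_m\ra^{2k}.
$$
By Lemma~\ref{postype}, different values of $m$ involve different characters of the angles. Thus the $b_m$ are pairwise orthogonal, and $\E\,{\mathcal R}(u_m,u_{m'})=0$ for $m\neq m'$. We deduce
$$
\E|\partial_{\psi^\ell}H|^2\leq\frac C\ell\sum_{m\geq1}|\hat\psi(\xi_m)|^2\la\xi_m\ra^{2k},\qquad\E\,{\mathcal R}(B,B)=O(1/\ell).
$$
Next, $\int u\psi_i=2\,{\rm Re}\,B_i$ with $B_i=\sum_{m\geq1}\overline{\hat\psi_i(\xi_m)}u_m$, and $\bar\partial_nB_i=0$ on $\U_N$ for $n>N$. Therefore
$$
\E\,{\mathcal R}(A,A)\leq C_F\sum_i\E\,{\mathcal R}(B_i,B_i)=O(1/\ell).
$$
By the Cauchy-Schwarz inequality, the last term in \eqref{gibbs} tends to zero as $\ell\to\infty$. Since $\int\psi^\ell\psi_i\to\int\psi\psi_i$, we can pass to the limit and we get
$$
\Big|\int\partial_\psi A\,d\mu\Big|\leq C\|\psi\|_{H^k}\sup|A| .
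$$
By density this extends to $\psi\in C_c^\infty$. We apply it to $A(\cdot+s\psi)$ and integrate over $0\leq s\leq1$. The functions \eqref{cyl} form an algebra which generates the Borel sets of $\X$, so we obtain \eqref{TV}. This completes the proof of Theorem~\ref{states}.

%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{flow}}
From now on, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\R)$, and $L^2_+=\Pi L^2(\R)$. Let $X$ be the multiplication by $x$ on $\{f\in L^2_+:xf\in L^2\}$, which is a closed symmetric operator.
Its adjoint $X^*$ acts as $i\partial_\xi$ on the functions with $\hat f\in H^1(0,\infty)$. For such $f$ there is a constant $c(f)$ with
\begin{equation}\label{Xstar}
xf=X^*f+c(f),\qquad{\rm Im}\,\la X^*f,f\ra=-\pi|c(f)|^2 .
\end{equation}
For $z\in\C$ with $y={\rm Im}\,z>0$, the kernel of $X^*-\bar z$ is spanned by the unit vector
$k_z(x)=\sqrt{y/\pi}\,(x-\bar z)^{-1}$.
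Let $\D$ be the intersection of $H^1(\R)$ with the domain of $X^*$, with its natural norm. By \eqref{Xstar} and the Rellich theorem, it is compactly embedded in $L^2_+$. We put $\|f\|_*=\|f\|+\|X^*f\|$.

\begin{lem}\label{elem}
For $u\in\X$ and $f\in\D$ we have
\begin{equation}\label{prod}
\|uf\|\leq C\|u\|_\X\big(\|f\|_*+\|f\|_*^{1/2}\|Df\|^{1/2}\big).
\end{equation}
Hence $L_uf=Df-\Pi(uf)$ is symmetric on $\D$, and
\begin{equation}\label{ell}
\|Df\|\leq2\|L_uf\|+C(1+\|u\|_\X)^2\|f\|_* .
\end{equation}
Moreover
\begin{equation}\label{gap}
\|(X^*-\bar z)f\|\geq y\,{\rm dist}(f,\C k_z).
\end{equation}
\end{lem}
\begin{proof}
Write $f=c(f)/(x+i)+f_0$, where $(x+i)f_0=(X^*+i)f$ and $|c(f)|\leq\|f\|_*$. Since $2a<1$, we have $\|u/(x+i)\|\leq C\|u\|_\X$, and
\begin{align*}
\|uf_0\|^2&\leq\|u\|_\X^2\sum_j\la j\ra\,\|f_0\|_{L^\infty(j,j+1)}^2\\
&\leq C\|u\|_\X^2\,\|\la x\ra f_0\|\,\big(\|f_0\|+\|Df_0\|\big).
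\end{align*}
This gives \eqref{prod}, and \eqref{ell} follows by Young's inequality.
For \eqref{gap} we may assume $f\perp k_z$. The operator $X-z$ satisfies $\|(X-z)g\|\geq y\|g\|$, so its range is closed and equal to $k_z^\perp$. Writing $f=(X-z)g$, we get
$\|f\|^2=\la(X^*-\bar z)f,g\ra\leq y^{-1}\|(X^*-\bar z)f\|\,\|f\|$.
\end{proof}

For $u,v\in\X$ and $t\in\R$, we write $u\xrightarrow{t}v$ if there is a unitary operator $V$ on $L^2_+$ such that $V\D=\D$ and
\begin{equation}\label{rel}
L_vV=VL_u,\qquad X^*V=V(X^*-2tL_u)\qquad\hbox{on }\D .
\end{equation}
Taking the inverse and the product of such operators, we see that $u\xrightarrow{t}v$ implies $v\xrightarrow{-t}u$, and that $u\xrightarrow{t}v\xrightarrow{s}w$ implies $u\xrightarrow{t+s}w$.
Conjugating by $\tau_b$, we see that $u\xrightarrow{t}v$ implies $\tau_bu\xrightarrow{t}\tau_bv$.

The next lemma transfers to the line the computation of G\'erard on the circle.

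\begin{lem}\label{periodic}
If $u(t)$ is a smooth periodic solution of \eqref{bo}, then $u(0)\xrightarrow{t}u(t)$.
\end{lem}
\begin{proof}
By scaling we may assume that the period is $2\pi$. Let $K(t)$ be the Lax operator of $u(t)$ on the Hardy space $L^2_+(\T_1)$, and let $K=K(0)$.
By \cite{G}, there is a unitary operator $U$ on $L^2_+(\T_1)$, generated by the Lax pair, such that
$$
K(t)U=UK,\qquad U^*S^*U=e^{it(K+1)^2}S^*e^{-itK^2}.
$$
Set $V_\kappa=Ue^{it(K+\kappa)^2}$ for $0\leq\kappa\leq1$. The second identity says that $S^*V_0=V_1S^*$.

We identify $f\in L^2_+$ with the family $f_\kappa=\sum_{n\geq0}\hat f(\kappa+n)e_n$, $0\leq\kappa\leq1$. Then $L_{u(t)}$ acts as $K(t)+\kappa$.
The domain of $X^*$ consists of the $f$ such that $\kappa\mapsto f_\kappa$ is in $H^1$ and $f_1=S^*f_0$, and $X^*$ acts as $i\partial_\kappa$.
Define $(Vf)_\kappa=V_\kappa f_\kappa$. Then $V$ is unitary, it maps $H^1\cap L^2_+$ onto itself, and $L_{u(t)}V=VL_{u(0)}$. For $f\in\D$ we have
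$$
i\partial_\kappa(V_\kappa f_\kappa)=V_\kappa\big(i\partial_\kappa-2t(K+\kappa)\big)f_\kappa,\qquad V_1f_1=S^*V_0f_0 .
$$
Thus $Vf\in\D$ and \eqref{rel} holds. The same computation for $V^*$ gives $V\D=\D$.
\end{proof}

Let $Pv(z)=\int v|k_z|^2dx$ be the Poisson extension of $v\in\X$. It is continuous in $v$ and it determines $v$.

\begin{lem}\label{graph}
The set of $(t,u,v)$ such that $u\xrightarrow{t}v$ is closed in $\R\times\X\times\X$.
If $u\xrightarrow{t}v$, then $\phi=V^*k_z$ is a unit vector spanning the kernel of $X^*-2tL_u-\bar z$ in $\D$, and
\begin{equation}\label{formula}
Pv(z)=\frac1{2y}-\la L_u\phi,\phi\ra .
\end{equation}
In particular $v$ is determined by $t$ and $u$.
\end{lem}
\begin{proof}
The description of the kernel follows from \eqref{rel}. Since $\la Dk_z,k_z\ra=1/2y$, we have $\la L_u\phi,\phi\ra=\la L_vk_z,k_z\ra=1/2y-Pv(z)$.

Let $u_j\xrightarrow{t_j}v_j$, with operators $V_j$, and let $(t_j,u_j,v_j)\to(t,u,v)$. By \eqref{rel}, \eqref{prod} and \eqref{ell}, the operators $V_j$ and $V_j^*$ are uniformly bounded on $\D$.
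Since $\D$ is dense and compactly embedded in $L^2_+$, along a subsequence both converge strongly on $L^2_+$. The limit $V$ of $V_j$ is then unitary.
For $f\in\D$, the convergences $V_jf\to Vf$ and $V_j^*f\to V^*f$ also hold weakly in $\D$, so $V\D=\D$.
By \eqref{prod}, $L_{u_j}\to L_u$ and $L_{v_j}\to L_v$ in norm, as operators from $\D$ to $L^2_+$. We can thus pass to the weak limit in \eqref{rel}. This completes the proof of Lemma~\ref{graph}.
\end{proof}

Let us now prove Theorem~\ref{flow}. We define $\Phi_t(u)=v$ when $u\xrightarrow{t}v$, and we let $\X_t$ be the domain of $\Phi_t$.
By Lemma~\ref{graph} and the Lusin-Souslin theorem, $(t,u)\mapsto\Phi_t(u)$ is a Borel map on a Borel set. The group property and the commutation with translations were noticed after \eqref{rel}. Assertion (i) follows from Lemmas~\ref{periodic} and \ref{graph}.

Let $\rho_j=\rho_{\ell_j,N_j}\to\mu$. The law of $(u(0),u(t))$ under $\rho_j$ has both marginals equal to $\rho_j$, so these laws are tight. They are carried by the graph of $\Phi_t$, which is closed.
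Every limit point is thus carried by this graph and has both marginals equal to $\mu$. This proves (ii).

For $\psi\in C_c^\infty(\R;\R)$, let $Q_\psi(u)=\int(u^2\psi'-u|D|\psi')\,dx$. This function is continuous on $\X$ and bounded by $C(1+\|u\|_\X^2)$. For $A$ bounded and continuous on $\X$, equation \eqref{bo} gives
$$
\E_{\rho_j}\Big(A(u(0))\int(u(t)-u(0))\psi\,dx\Big)=\int_0^t\E_{\rho_j}\big(A(u(0))\,Q_\psi(u(s))\big)ds .
$$
By \eqref{tail} with $J=0$, and since $r>2$, the random variables involved are uniformly integrable. Using (ii) and dominated convergence in $s$, we pass to the limit. As $A$ is arbitrary, for each $t$ we have $\mu$ almost surely
$$
\int(\Phi_t(u)-u)\psi\,dx=\int_0^tQ_\psi(\Phi_s(u))\,ds .
$$
Moreover $\int\|\Phi_s(u)\|_\X^2\,d\mu=\int\|u\|_\X^2\,d\mu<\infty$. Fubini's theorem and a countable dense set of $\psi$ give (iii). This completes the proof of Theorem~\ref{flow}.

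%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}
In this section $\nu$ is a probability measure on $\X$ which is invariant under translations, with $\nu(\X_t)=1$ and $\nu$ invariant under $\Phi_t$ for every $t$. For $\psi\in C_c^\infty(\R;\R)$ we set
$$
{\mathcal N}_\nu(\psi)=\liminf_{n\to\infty}\,n\,\|\nu^{\psi/n}-\nu\|_{TV}.
$$
By the triangle inequality and the lower semicontinuity of the total variation,
\begin{equation}\label{lip}
\|\nu^{c\psi}-\nu\|_{TV}\leq|c|\,{\mathcal N}_\nu(\psi),\qquad c\in\R,
\end{equation}
whenever the right hand side is finite.
Fix $\chi\in C_c^\infty(\R;[0,1])$ with $\chi=1$ on $[-1,1]$, and let $\chi_R=\chi(\cdot/R)$. We shall assume that, as $R\to\infty$ along the powers of $2$,
\begin{equation}\label{Q}
{\mathcal N}_\nu(\chi_R)=o(R^{4/5}),\qquad{\mathcal N}_\nu(x\chi_R)=o(R^{8/5}).
\end{equation}
For a Gibbs state, \eqref{TV} gives the better bounds $O(R^{1/2})$ and $O(R^{3/2})$.

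\subsection{Translating the solution at a late time}
We begin with a bound on the speed of propagation. For $v\in\X$, $f\in L^2_+$ and $\delta>0$, let
$$
M(v,f,\delta)=\inf_{g\in\D}\Big(\|f-g\|+\delta\big(\|X^*g\|+2\|L_vg\|+2|c(g)|\big)\Big).
$$
Since $\D$ is dense, $M(v,f,\delta)\to0$ as $\delta\to0$.

\begin{lem}\label{cone}
Let $u\xrightarrow{t}v$, with operator $V$, and let $|t|\geq1$. If $\delta\geq\max(|t|/R,R^{-1/2})$, then
$$
\|V^*f\|_{L^2(|x|>R)}\leq M(v,f,\delta),\qquad f\in L^2_+ .
$$
\end{lem}
\begin{proof}
For $g\in\D$ we have $X^*V^*g=V^*(X^*+2tL_v)g$. Since $L_v$ is symmetric, \eqref{Xstar} gives $|c(V^*g)|=|c(g)|$, and then
$$
\|V^*g\|_{L^2(|x|>R)}\leq R^{-1}\big(\|X^*g\|+2|t|\,\|L_vg\|\big)+\sqrt{2/R}\,|c(g)| .
$$
It remains to use that $V$ is unitary.
\end{proof}

Fix $b,s\in\R$. For large $|t|$, let $R=R(t)$ be the smallest power of $2$ with $R\geq|t|^{5/4}$, and let
\begin{equation}\label{eps}
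\epsilon_t(x)=\frac1{2t}\Big(b-\frac{s\,x}{t+s}\Big)\chi_R(x).
\end{equation}
Then $\|\epsilon_t\|_{L^\infty}\to0$ as $|t|\to\infty$. By \eqref{lip} and \eqref{Q}, we also have
\begin{equation}\label{cheap}
\|\nu^{\epsilon_t}-\nu\|_{TV}\to0 .
\end{equation}
In particular $u+\epsilon_t\in\X_t$ with probability tending to one. The following proposition is the key step.

\begin{prop}\label{key}
Assume \eqref{Q}. For every $z$ with $y={\rm Im}\,z>0$,
$$
P[\Phi_t(u+\epsilon_t)](z+b)-P[\Phi_{t+s}(u)](z)\longrightarrow0
$$
in probability with respect to $\nu$, as $|t|\to\infty$.
\end{prop}
\begin{proof}
Let $u'=u+\epsilon_t$, $v=\Phi_{t+s}(u)$ and $v'=\Phi_t(u')$, and let $V$, $V'$ be the corresponding unitary operators. The vector $\phi=V^*k_z$ satisfies
$$
X^*\phi=2(t+s)L_u\phi+\bar z\phi,\qquad x\phi=X^*\phi+c(\phi),\qquad|c(\phi)|=\sqrt{y/\pi}.
$$
Using these identities and \eqref{eps}, we compute
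\begin{align*}
(X^*-2tL_{u'}-\bar z-b)\phi&=2sL_u\phi-b\phi+2t\,\Pi(\epsilon_t\phi)\\
&=\Pi\big[(1-\chi_R)(2sL_u\phi-b\phi)\big]-\frac s{t+s}\,\Pi\big[\chi_R(\bar z\phi+c(\phi))\big].
\end{align*}
Let $\eta$ be the norm of this vector. Since $L_u\phi=V^*L_vk_z$, Lemma~\ref{cone} with $\delta=C|t|^{-1/4}$ gives
\begin{equation}\label{eta}
\eta\leq2|s|\,M(v,L_vk_z,\delta)+|b|\,M(v,k_z,\delta)+C_{s,z}\frac{\sqrt R}{|t|}.
\end{equation}
The right hand side is a function of $v$ and $t$ which tends to zero for each fixed $v$. The law of $v$ is $\nu$ for every $t$, so it tends to zero in probability.

By \eqref{rel}, $\eta=\|(X^*-\bar z-b)V'\phi\|$. Hence, by \eqref{gap}, there is a unit multiple $\phi'$ of $V'^*k_{z+b}$ with $\|\phi-\phi'\|\leq\sqrt2\,\eta/y$. We have
$$
\|L_{u'}\phi\|\leq\|L_vk_z\|+\|\epsilon_t\|_{L^\infty},\qquad\|L_{u'}\phi'\|=\|L_{v'}k_{z+b}\| .
$$
Formula \eqref{formula} and the symmetry of $L_{u'}$ now give
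\begin{multline*}
|Pv'(z+b)-Pv(z)|=|\la L_u\phi,\phi\ra-\la L_{u'}\phi',\phi'\ra|\\
\leq\|\epsilon_t\|_{L^\infty}+\frac{\sqrt2\,\eta}y\big(\|L_vk_z\|+\|L_{v'}k_{z+b}\|+\|\epsilon_t\|_{L^\infty}\big).
\end{multline*}
The law of $v$ is $\nu$, and by \eqref{cheap} the law of $v'$ tends to $\nu$ in total variation. The last factor is thus bounded in probability, and we conclude by \eqref{eta}. This completes the proof of Proposition~\ref{key}.
\end{proof}

\subsection{A criterion for mixing}
Choose a sequence $(F_n)$ of bounded continuous functions on $\X$, each depending only on the restriction of $u$ to a bounded interval, which separates points and is stable under products. Set
$$
\iota(u)=\Big(\limsup_{j\to\infty}\frac1j\int_0^jF_n(\tau_bu)\,db\Big)_{n}.
$$
By the ergodic theorem, for every translation invariant measure, the map $\iota$ generates $\I$ up to null sets, and the disintegration along $\iota$ is the ergodic decomposition. Moreover
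\begin{equation}\label{blind}
\iota(u+\psi)=\iota(u),\qquad\forall\,u\in\X,\ \psi\in C_c^\infty(\R;\R).
\end{equation}

\begin{prop}\label{criterion}
Assume \eqref{Q}. Then every $\I$-measurable function is invariant under every $\Phi_s$, up to null sets. For every $B\in L^2(\nu)$, the functions $B\circ\Phi_t$ converge weakly to $\E_\nu(B|\I)$ as $|t|\to\infty$.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the set of functions $g(Pu(z_1),\dots,Pu(z_d))$ with $g$ bounded and Lipschitz. It is dense in $L^2(\nu)$.
Let $B\in\mathcal C$, and let $A$ be either an element of $\mathcal C$ or a bounded Borel function of $\iota$. We claim that for all $b,s\in\R$,
\begin{equation}\label{claim}
\int A\cdot(B\circ\tau_b\circ\Phi_t)\,d\nu-\int A\cdot(B\circ\Phi_{t+s})\,d\nu\longrightarrow0,\qquad|t|\to\infty .
\end{equation}
Indeed, by \eqref{cheap} we can replace $u$ by $u+\epsilon_t$ in the first integral, where the integrand is set to zero outside $\X_t$.
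Since $P[\tau_bv](z)=Pv(z+b)$, Proposition~\ref{key} shows that $B(\tau_b\Phi_t(u+\epsilon_t))-B(\Phi_{t+s}(u))\to0$ in $L^1(\nu)$.
Finally, $A(u+\epsilon_t)-A(u)$ is $O(\|\epsilon_t\|_{L^\infty})$ if $A\in\mathcal C$, and it vanishes by \eqref{blind} if $A$ is a function of $\iota$.
This proves \eqref{claim}. It also shows that the convergence is uniform over all $\I$-measurable $A$ with $|A|\leq1$.

Let $W$ be bounded and $\I$-measurable. Since $\Phi_t$ commutes with translations, $W\circ\Phi_t$ is $\I$-measurable as well. We apply \eqref{claim} with $b=0$ and $A=W\circ\Phi_t$. By the invariance of $\nu$, the left hand side does not depend on $t$, so
$$
\int WB\,d\nu=\int W\cdot(B\circ\Phi_s)\,d\nu=\int(W\circ\Phi_{-s})\,B\,d\nu .
$$
As $B\in\mathcal C$ is arbitrary, $W\circ\Phi_{-s}=W$ almost everywhere. This is the first assertion.

Next we apply \eqref{claim} with $s=0$ and $A\in\mathcal C$. By density, $(B\circ\tau_b-B)\circ\Phi_t$ tends weakly to zero for every $B\in L^2(\nu)$ and every $b$.
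The functions $B\circ\tau_b-B$ span a dense subspace of the orthogonal complement of the $\I$-measurable functions. Hence $(B-\E_\nu(B|\I))\circ\Phi_t$ tends weakly to zero, while $\E_\nu(B|\I)\circ\Phi_t=\E_\nu(B|\I)$. This completes the proof of Proposition~\ref{criterion}.
\end{proof}

\subsection{End of the proof}
Let $\mu$ be a Gibbs state. By Theorems~\ref{states} and \ref{flow}, Proposition~\ref{criterion} applies to $\nu=\mu$. This gives Theorem~\ref{main}(i).

It also gives $\iota\circ\Phi_t=\iota$ almost everywhere. Hence, for each $t$, almost every $\mu_\iota$ is carried by $\X_t$ and invariant under $\Phi_t$.
By Fubini's theorem, almost every $\mu_\iota$ has this property for almost every $t$. The set of such $t$ is a subgroup of $\R$, so it is all of $\R$.

By \eqref{blind}, the measures $\mu_\iota$ and $\mu_\iota^\psi$ are carried by the same fiber of the map $\iota$. Therefore
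$$
\int\|\mu_\iota^\psi-\mu_\iota\|_{TV}\,dP(\iota)=\|\mu^\psi-\mu\|_{TV}.
$$
Fatou's lemma and \eqref{TV} give $\int{\mathcal N}_{\mu_\iota}(\psi)\,dP(\iota)\leq C\|\psi\|_{H^k}$, and so
$$
\int\sum_{R=1,2,4,\dots}\Big(R^{-4/5}{\mathcal N}_{\mu_\iota}(\chi_R)+R^{-8/5}{\mathcal N}_{\mu_\iota}(x\chi_R)\Big)dP(\iota)<\infty .
$$
Thus almost every $\mu_\iota$ satisfies \eqref{Q}. Since $\I$ is trivial for $\mu_\iota$, Proposition~\ref{criterion} shows that $\mu_\iota$ is mixing.
Finally ${\mathcal N}_{\mu_\iota}(\chi)<\infty$ almost surely. By \eqref{lip}, the law of $\int u\chi$ under $\mu_\iota$ is then continuous in total variation under translations of $\R$, so it has no atoms. This completes the proof of Theorem~\ref{main}.

%%%%%%%%%%%%%%%%%%%%
\section{Appendix. Long time behaviour on the circle and on the line}
On the circle, every solution of \eqref{bo} in $H^s$, $s>-1/2$, is almost periodic \cite{GK,GKT}, and its time averages depend on the actions of the datum.
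On the line, decaying solutions split into solitons and radiation \cite{GGM}. At thermal equilibrium on the line we have a third behaviour.

\begin{cor}
Let $\mu$ be a Gibbs state. For almost every pure phase $\mu_\iota$ the following holds.
\begin{itemize}
\item[(i)] If $A\in L^1(\mu_\iota)$, then for $\mu_\iota$ almost every $u$,
$$
\lim_{T\to\infty}\frac1T\int_0^TA(\Phi_t(u))\,dt=\lim_{R\to\infty}\frac1R\int_0^RA(\tau_bu)\,db=\int A\,d\mu_\iota .
$$
\item[(ii)] If the law of the datum is absolutely continuous with respect to $\mu_\iota$, then the probability that $\Phi_t(u)$ belongs to a given Borel set tends to the $\mu_\iota$ measure of this set as $|t|\to\infty$.
\item[(iii)] For $\mu_\iota$ almost every $u$, the solution $\Phi_t(u)$ is not almost periodic in time, even when tested against $\chi$.
\end{itemize}
\end{cor}
\begin{proof}
Assertion (i) follows from Theorem~\ref{main} and Birkhoff's ergodic theorem. Assertion (ii) follows from mixing, after approximating the density by bounded functions.
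For (iii), let $A(u)=\arctan\int u\chi$, which is not constant for $\mu_\iota$. By (i), for almost every $u$ and all rational $s$,
$$
\lim_{T\to\infty}\frac1T\int_0^TA(\Phi_{t+s}(u))A(\Phi_t(u))\,dt=\int A\cdot(A\circ\Phi_s)\,d\mu_\iota=:\Gamma(s).
$$
If $t\mapsto\int\Phi_t(u)\chi$ were almost periodic, the left hand side would be an almost periodic function of $s$. Then $\Gamma(s)$ would come arbitrarily close to $\Gamma(0)$ for arbitrarily large rational $s$. But $\Gamma(s)\to(\int A\,d\mu_\iota)^2<\Gamma(0)$.
\end{proof}

Two questions remain open.
\\[0.2cm]
Question 1 : Is the Gibbs state unique and pure, for every $G$ as in \eqref{hypG} ?
\\
Question 2 : At which rate do the time correlations decay ?

\end{document}
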